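\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\rN}{\mathrm{N}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tL}{\widetilde{L}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\sh}{\mathrm{sh}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
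\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{On the extension of representations of Levi subgroups of finite reductive groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every irreducible representation of a Levi subgroup of a finite reductive group, over an algebraically closed field of any characteristic, extends to its stabilizer in the normalizer. It follows that the cocycle of modular Harish-Chandra theory is always trivial.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cocycles attached to Levi subgroups}

Let $G$ be a connected reductive group over $\overline{\mathbb{F}}_p$, and let $F$ be the Frobenius endomorphism of an $\mathbb{F}_q$-structure on $G$. By a \emph{Levi subgroup} we mean an $F$-stable Levi factor $L$ of a parabolic subgroup. The parabolic subgroup need not be $F$-stable, and $L$ is called \emph{split} if it can be chosen so. Let $X$ be a simple $L^F$-module over an algebraically closed field $\bk$, and let $\rN_G(L)^F_X$ be its stabilizer in $\rN_G(L)^F$. Clifford theory attaches to $X$ a class
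\[
\alpha_X \in \sH^2(W_X,\bk^\times), \qquad W_X := \rN_G(L)^F_X/L^F,
\]
which vanishes exactly when $X$ extends to $\rN_G(L)^F_X$. The question whether it vanishes arises in two parts of the subject.

The first is Harish-Chandra theory, where $L$ is split and $X$ is cuspidal. In characteristic $0$, Howlett--Lehrer~\cite{HL1} described the endomorphism algebra of the induced module as an extended Hecke algebra twisted by $\alpha_X$. The twist was then removed by Lusztig~\cite{Lu2} when $G$ has connected center, and by Geck~\cite{Ge} in general. Geck--Hiss--Malle~\cite{GHM} carried the Howlett--Lehrer description over to all characteristics different from $p$. To our knowledge, the triviality of the cocycle in that generality has remained open.

The second is the study of the local-global counting conjectures, where $\bk=\bC$ and $L$ is $d$-split, i.e.~the centralizer of a $\Phi_d$-torus. For centralizers of Sylow $\Phi_d$-tori, Sp\"ath~\cite{Sp1,Sp2} proved type by type that all irreducible characters extend. This is an ingredient of the proof of the McKay conjecture~\cite{CS}. The corresponding approach to the conjectures of Alperin--McKay and Dade asks for extensions from the other $d$-split Levi subgroups too, see~\cite{BS,Ro}. These have been obtained in type $A$~\cite{BS} and in type $C$~\cite{Br}, but we know of no general result. For non-singular characters of maximal tori, see also~\cite{Ka}.

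The main goal of this paper is to answer both questions, by an argument which applies to all Levi subgroups.

\subsection{Statement}

\begin{theorem}
\label{thm:main}
Let $L$ be any Levi subgroup of $G$, and let $\bk$ be an algebraically closed field of any characteristic. Every simple $\bk L^F$-module extends to its stabilizer in $\rN_G(L)^F$.
\end{theorem}

There is no condition on $p$, on $q$ or on the center of $G$, and the module need not be cuspidal in any sense.

\begin{corollary}
\label{cor:main}
Assume that $\mathrm{char}(\bk)\neq p$, that $L$ is split and that $X$ is a cuspidal simple $\bk L^F$-module. Write $W_X=W_X^{\mathrm r}\rtimes \Omega$, where $W_X^{\mathrm r}$ is generated by the reflections in $W_X$ and $\Omega$ is the stabilizer of one of its chambers. Then the endomorphism algebra of the module obtained from $X$ by Harish-Chandra induction to $G^F$ is the untwisted semidirect product $\cH\rtimes\Omega$, where $\cH$ is an Iwahori--Hecke algebra of $W_X^{\mathrm r}$ with parameters in $\bk^\times$.
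\end{corollary}

Our method is taken from the generalized Springer correspondence. In the work of Psaromiligkos--Riche on disconnected groups~\cite{PR}, which builds on~\cite{AHJR}, an induced cuspidal sheaf is traded for a local system. This local system comes from a Galois covering, defined using the regular part of the center of a Levi subalgebra. Clifford theory then identifies its endomorphism algebra with a twisted group algebra of the stabilizer of the cuspidal datum. We follow this pattern for finite reductive groups, and use it to compute the twist. There are three steps.
\begin{enumerate}
\item \emph{A local system}. We spread a Deligne--Lusztig representation out to a local system on a complement of hyperplanes, equivariant under the normalizer of the torus. Its multiplicity spaces are equivariant up to a difference of two Clifford classes. On a complement of hyperplanes, such a twist is killed by the rank (Proposition~\ref{prop:transfer}).
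\item \emph{Characteristic $0$}. The Gelfand--Graev character now settles the case of tori. From tori we pass to cuspidal modules, and then to all modules.
\item \emph{Positive characteristic}. A general argument with the Cartan matrix reduces this case to the previous one. It needs \emph{all} ordinary characters of $L^F$, even if $X$ is cuspidal.
\end{enumerate}

Several ingredients have earlier sources. The use of a constituent of multiplicity one to trivialize a cocycle goes back to~\cite{Lu2,Ge}, and has a geometric counterpart in~\cite[\S 3]{AHJR}. The maps between Deligne--Lusztig varieties that we glue together are the cyclic shifts of~\cite{DL}, which were used to construct braid actions in~\cite{BM,DM}. The choice of chambers by means of successive eigenspaces is inspired by~\cite{HN}.

\begin{remark}
We do not consider the endomorphisms defining the Suzuki and Ree groups. Nor do we prove that extensions can be chosen compatibly with field and graph automorphisms, which the inductive conditions for the counting conjectures require in addition.
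\end{remark}

\subsection{Outline}

Section~\ref{sec:prelim} contains the facts we need about finite groups, including step~(3). In Section~\ref{sec:def} we introduce a refinement of $\alpha_X$ which is adapted to regular embeddings, and we construct the local system. Cuspidal modules are treated in Section~\ref{sec:cusp}. In Section~\ref{sec:series} we complete the proofs and give two examples.

\section{Preliminaries on representations of finite groups}
\label{sec:prelim}

\subsection{Obstruction classes}
\label{ss:obstruction}

Let $\bk$ be an algebraically closed field. For a finite group $A$ we write $\sH^2(A)$ for $\sH^2(A,\bk^\times)$, with additive notation. If $A$ acts projectively with class $\beta$ on a space of dimension $m$, then $m\beta=0$, as one sees by taking determinants. Recall that $\sH^2(A)=0$ if $A$ is a subquotient of $\fS_3$.

Let $N$ be a normal subgroup of a finite group $C$, and let $X$ be a $C$-stable simple $\bk N$-module. The isomorphisms between $X$ and its conjugates are unique up to scalars, and define a class $\alpha_X\in\sH^2(C/N)$. It vanishes if and only if $X$ extends to $C$, and it governs the twisted group algebra $\End_C(\mathrm{Ind}_N^C X)$; see~\cite[\S 11]{CR} or~\cite[\S 2]{PR}. We will also use the following consequence of the inflation-restriction sequence: if every $C$-invariant linear character of $N$ extends to $C$, then inflation $\sH^2(C/N)\to\sH^2(C)$ is injective.

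\begin{lemma}
\label{lem:tensor}
\begin{enumerate}
\item Assume that $N=N_1\times\dots\times N_t$ and that $C$ permutes the factors. Let $\kappa=\prod\kappa_i$ be a $C$-invariant linear character of $N$. If each $\kappa_i$, seen as a character of $N$, extends to the stabilizer of $i$ in $C$, then $\kappa$ extends to $C$.
\item Let $A$ act on an algebra $\cH_1\otimes\dots\otimes\cH_t$, permuting the factors, and let $E=E_1\otimes\dots\otimes E_t$ be an $A$-stable finite-dimensional simple module. If for each $i$ the stabilizer of $i$ acts linearly on $E_i$, compatibly with its action on $\cH_i$, then $A$ acts linearly and compatibly on $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases choose one index in each orbit, apply tensor induction~\cite[\S 13A]{CR} from its stabilizer, and take the tensor product over the orbits.
\end{proof}

\subsection{Change of characteristic}

\begin{proposition}
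\label{prop:modular}
Let $N$ be a normal subgroup of a finite group $C$, and assume that every complex irreducible character of $N$ extends to its stabilizer in $C$. Then every simple $\bk N$-module extends to its stabilizer in $C$.
\end{proposition}

\begin{proof}
We may assume that $\mathrm{char}(\bk)=\ell>0$ and that the simple module $X$ is $C$-stable. The order of $\alpha_X$ is prime to $\ell$. So it suffices to fix a prime $r\neq\ell$ and a Sylow $r$-subgroup $D/N$ of $C/N$, and to prove that the restriction $\alpha$ of $\alpha_X$ to $D/N$ is zero.

Let $(c_{YZ})$ be the Cartan matrix of $\bk N$. Its determinant is a power of $\ell$, so its inverse $(c'_{YZ})$ has entries in $\bZ[1/\ell]$. Denoting by $\Phi_Y$ the ordinary character of the projective cover of a simple module $Y$, write
\[
\sum_Y c'_{XY}\Phi_Y=\sum_{\chi\in\mathrm{Irr}(N)}a_\chi\,\chi .
\]
This combination is $D$-invariant, and its reduction modulo $\ell$ is the class of $X$. If $d_{\chi X}$ are the decomposition numbers, we get $\sum_\chi a_\chi d_{\chi X}=1$. The terms of this sum are constant on $D$-orbits, and these orbits have $r$-power size. Hence there is a $D$-invariant $\chi$ with $r\nmid d_{\chi X}$.

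Extend $\chi$ to $D$ and reduce modulo $\ell$. If $Y$ is a composition factor of the result, then $Y|_N$ is semisimple, and $D/N$ acts projectively on $\Hom_N(X,Y)$ with class $-\alpha$. The dimensions of these spaces add up to $d_{\chi X}$, so $d_{\chi X}\,\alpha=0$. As $\alpha$ has $r$-power order, it is zero.
\end{proof}

\subsection{Twisted equivariant local systems}

Let a finite group $A$ act linearly on a complex vector space $\fz$, and let $\fz^\circ$ be the complement of a finite $A$-stable set of linear hyperplanes. Let $c$ be a $2$-cocycle of $A$ with class $\beta$. A local system $\mathcal E$ of $\bk$-vector spaces on $\fz^\circ$ is \emph{$\beta$-equivariant} if it is given isomorphisms $i_a:\mathcal E_u\to\mathcal E_{au}$, locally constant in $u$, such that $i_ai_b=c(a,b)\,i_{ab}$.

\begin{lemma}
\label{lem:hyperplanes}
If there is a $\beta$-equivariant local system of rank $m$ on $\fz^\circ$, then $m\beta=0$.
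\end{lemma}

\begin{proof}
Passing to the top exterior power, we may assume that $m=1$. The group $\sH_1(\fz^\circ,\bZ)$ has a basis of small loops around the hyperplanes, and the monodromy of our local system is constant on each orbit $O$ of hyperplanes. Call it $\lambda_O$. Let $\delta_O:\fz^\circ\to\bC^\times$ be the product of linear equations of the hyperplanes in $O$. The group $A$ multiplies $\delta_O$ by $n$-th roots of unity, where $n=|A|$. The function $\delta_O^n$ is therefore invariant.

Pull back under $\delta_O^n$ a rank-$1$ local system on $\bC^\times$ whose monodromy is an $n$-th root of $\lambda_O^{-1}$. The result is equivariant without twist. Tensoring with these local systems for all $O$, we obtain a constant $\beta$-equivariant local system of rank $1$. Its space of sections is a $1$-dimensional projective representation with class $\beta$.
\end{proof}

\section{Definitions}
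\label{sec:def}

We fix a prime $\ell_0\neq p$ and set $\bK=\overline{\mathbb{Q}}_{\ell_0}$.

\subsection{Symmetries of a Levi subgroup}

Let $G\subseteq\tG$ be an embedding, compatible with $F$, into a connected reductive group with the same derived subgroup. We will use two cases: $\tG=G$, and $\tG$ with connected center. An embedding of the second kind always exists~\cite[\S 1.7]{GM}. For a Levi subgroup $L$ of $G$ we set $\tL=L\cdot\mathrm{Z}(\tG)$. By Lang's theorem, $\tL^F/L^F=\tG^F/G^F=(\tG/G)^F$. Let
\[
\Xi:=\Hom(\tG^F/G^F,\bk^\times),\qquad \cS(L):=\rN_G(L)^F\times\Xi .
\]
We regard $L^F$ as a normal subgroup of $\cS(L)$, and write ${}^ng=ngn^{-1}$.

\begin{definition}
Let $V$ be a $\bk\tL^F$-module and let $\gamma=(n,\xi)\in\cS(L)$. A \emph{$\gamma$-operator} on $V$ is a linear automorphism $I$ such that $I(gv)=\xi(g)\,{}^ng\,I(v)$ for all $g\in\tL^F$ and $v\in V$.
\end{definition}

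The product of a $\gamma$-operator and a $\gamma'$-operator is a $\gamma\gamma'$-operator. Assume that $V$ is simple. Let $\cS(L)_V$ be the group of those $\gamma$ for which a $\gamma$-operator exists, and set $A_V=\cS(L)_V/L^F$. As in \S\ref{ss:obstruction}, these operators define a class
\[
\beta_V\in\sH^2(A_V).
\]
It vanishes if and only if the action of $L^F$ extends to an action of $\cS(L)_V$ in which each $\gamma$ acts by a $\gamma$-operator. We then say that $V$ is \emph{extendible}. For $\tG=G$ we have $\beta_V=\alpha_V$.

\begin{lemma}
\label{lem:descent}
Let $V$ be an extendible simple $\bK\tL^F$-module. Then every simple summand $X$ of $V|_{L^F}$ extends to its stabilizer in $\rN_G(L)^F$.
\end{lemma}

\begin{proof}
Fix an action of $\cS(L)_V$ as above, and let $\Xi_V=\Xi\cap\cS(L)_V$, a central subgroup. The abelian group $\tL^F/L^F$ acts on $\End_{L^F}(V)$ by conjugation, and its eigenvectors are the $(1,\xi)$-operators. So this algebra is spanned by the image of $\Xi_V$. It follows that $X$ is a joint eigenspace of $\Xi_V$, for some character $\kappa$. In particular $X$ is stable under $\cS(L)_V$.

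Extend $\kappa$ to $\Xi$, and multiply the action of $(n,\xi)$ on $X$ by $\kappa(\xi)^{-1}$. We obtain an action of $\cS(L)_V/\Xi_V$, which is a subgroup of $\rN_G(L)^F$. If $n$ stabilizes $X$, then $V$ and its conjugate under $n$ both lie above $X$, so they differ by a character in $\Xi$. Hence $n$ belongs to this subgroup.
\end{proof}

\subsection{Change of parabolic subgroup}
\label{ss:change}

Let $H'\subseteq H$ be Levi subgroups of $\tG$. In this subsection $P,P',P''$ are parabolic subgroups of $H$ with Levi factor $H'$, and $U,U',U''$ are their unipotent radicals. We say that $P'$ is \emph{between} $P$ and $P''$ if $U\cap U''\subseteq U'$. In this case every root of $U'$ is a root of $U$ or of $U''$, so that
\begin{equation}
\label{eq:between}
U'=(U'\cap U)(U'\cap U'').
\end{equation}
Consequently, if $x\in H/U$, $x'\in H/U'$ and $x''\in H/U''$ are cosets, seen as subsets of $H$, then
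\begin{equation}
\label{eq:cosets}
x\cap x'\neq\varnothing\ \text{ and }\ x'\cap x''\neq\varnothing\quad\Longrightarrow\quad\varnothing\neq x\cap x''\subseteq x'.
\end{equation}

The Deligne--Lusztig variety of $P$ is
\[
Y_P=\{x\in H/U\mid x\cap F(x)\neq\varnothing\},
\]
where $F(x)\in H/F(U)$. Its cohomology $\cR(P)=\sH_c^\bullet(Y_P,\bK)$ is a graded $(H^F,H'^F)$-bimodule, whose alternating sum defines Lusztig induction. If $P$ is $F$-stable, then $\cR(P)=\bK[H^F]e_P$, where $e_P$ is the averaging idempotent of $U^F$. In this case we use the same notation over any $\bk$ of characteristic different from $p$.

Let $\gamma=(n,\xi)\in G^F\times\Xi$, with $n$ normalizing $H$ and $H'$. The natural map $Y_P\to(\tG/G)^F$ splits $Y_P$ into open and closed pieces. Multiply the cohomology of the piece over $z$ by $\xi(z)$, and then conjugate by $n$. This defines isomorphisms $a_\gamma:\cR(P)\to\cR({}^nP)$ such that
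\begin{equation}
\label{eq:sym}
\begin{gathered}
a_\gamma(gmg')=\xi(gg')\,{}^ng\,a_\gamma(m)\,{}^ng',\qquad a_\gamma a_{\gamma'}=a_{\gamma\gamma'},\\
a_{(n,1)}(m)=nmn^{-1}\quad\text{if }n\in(H'\cap G)^F.
\end{gathered}
\end{equation}

We now define isomorphisms of bimodules $j_{P',P}:\cR(P)\to\cR(P')$ in two situations. In both, they visibly commute with the maps $a_\gamma$.

If $P$ and $P'$ are $F$-stable, we let $j_{P',P}$ be right multiplication by $e_{P'}$. This is an isomorphism whenever $\mathrm{char}(\bk)\neq p$, by~\cite{DD,HL2}. If $P''$ is $F$-stable as well and $P'$ is between $P$ and $P''$, then~\eqref{eq:between} and Lang's theorem give $e_Pe_{P'}e_{P''}=e_Pe_{P''}$, that is,
\begin{equation}
\label{eq:trans}
j_{P'',P'}\,j_{P',P}=j_{P'',P}.
\end{equation}

For the second situation, call $(P,P')$ \emph{admissible} if $P'$ is between $P$ and $F(P)$, and $F(P)$ is between $P'$ and $F(P')$. For $x\in Y_P$, let $\sh(x)$ be the coset of $U'$ which contains $x\cap F(x)$.

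\begin{lemma}
\label{lem:shift}
If $(P,P')$ is admissible, then $\sh$ is an $H^F\times H'^F$-equivariant morphism $Y_P\to Y_{P'}$, and it induces an isomorphism $j_{P',P}:\cR(P)\to\cR(P')$. If $(P',P'')$ and $(P,P'')$ are also admissible and $P''$ is between $P'$ and $F(P)$, then~\eqref{eq:trans} holds.
\end{lemma}

\begin{proof}
The map $\sh$ is the composition of the morphisms $Y_P\to H/(U\cap F(U))\to H/U'$. The coset $x'=\sh(x)$ meets $F(x)$, and $F(x)$ meets $F(x')$. So~\eqref{eq:cosets} gives
\begin{equation}
\label{eq:shift}
\varnothing\neq x'\cap F(x')\subseteq F(x),
\end{equation}
and $x'\in Y_{P'}$. The pairs $(P',F(P))$ and $(F(P),F(P'))$ are admissible too. By~\eqref{eq:shift}, in the sequence
\[
Y_P\to Y_{P'}\to Y_{F(P)}\to Y_{F(P')}
\]
the composition of two consecutive maps is $F$. These maps therefore become isomorphisms after perfection, and they induce isomorphisms in cohomology.

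For the last claim, note that $x'\cap F(x)$ lies in a single coset of $U''$. It contains both $x\cap F(x)$ and $x'\cap F(x')$. So $x$ and $x'$ have the same image in $Y_{P''}$.
\end{proof}

\subsection{A local system and its applications}

In this subsection $\bk=\bK$. Let $L$ be a Levi subgroup of $G$, let $T$ be an $F$-stable maximal torus of $L$, and set $\cS=\cS(T)\cap\cS(L)$.

\begin{proposition}
\label{prop:local-system}
There exist a complex representation $\fz$ of $\cS/T^F$, a stable complement of hyperplanes $\fz^\circ\subseteq\fz$, and a graded local system $\cF$ of finite-dimensional $(\tL^F,\tT^F)$-bimodules on $\fz^\circ$, with the following properties.
\begin{enumerate}
\item The alternating sum of each fiber defines the Deligne--Lusztig induction $R_{\tT}^{\tL}$.
\item For $\gamma\in\cS$ there are isomorphisms $a_\gamma:\cF_u\to\cF_{\gamma u}$, locally constant in $u$, which satisfy~\eqref{eq:sym} with $H=\tL$ and $H'=\tT$.
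\end{enumerate}
\end{proposition}

\begin{proof}
The map $\lambda\mapsto F\circ\lambda$ on the cocharacter lattice $Y$ of $\tT$ has the form $q\phi$, with $\phi$ of finite order. Let $d_1<\dots<d_m$ be the orders of the eigenvalues of $\phi$, and let $\fz_k\subseteq Y\otimes\bC$ be the eigenspace for $\exp(2\pi i/d_k)$. Let $H_k\supseteq\tT$ be the Levi subgroup of $\tL$ whose roots are those vanishing on $\fz_1,\dots,\fz_k$. A root which vanishes on $\fz_k$ vanishes on its Galois conjugates, so
\[
\tL=H_0\supseteq H_1\supseteq\dots\supseteq H_m=\tT .
\]
Let $\fz_k^\circ\subseteq\fz_k$ be the locus where no root of $H_{k-1}$ outside $H_k$ vanishes. All these objects are stable under $\cS$, which acts through its first factor.

Fix $k$ and write $d=d_k$. For $u\in\fz_k^\circ$ and $t\in\bR$, set $v_t=\mathrm{Re}(e^{it}u)\in Y\otimes\bR$. If $\alpha$ is a root of $H_{k-1}$ outside $H_k$, then $t\mapsto\alpha(v_t)$ is a nonzero sinusoid. Call $t$ \emph{generic} for $u$ if none of these functions vanishes at $t$. A generic $t$ defines a parabolic subgroup $P_t=P_t(u)$ of $H_{k-1}$ with Levi factor $H_k$, whose roots are those which are nonnegative on $v_t$. We have the following two properties, for generic values of the parameters:
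\begin{itemize}
\item $F(P_t)=P_{t+2\pi/d}$, because $\phi(v_t)=v_{t+2\pi/d}$;
\item if $t\leq t'\leq t''\leq t+\pi$, then $P_{t'}$ is between $P_t$ and $P_{t''}$.
\end{itemize}
The second one holds because a sinusoid which is positive at both ends of an interval of length at most $\pi$ is positive on that interval.

If $d=1$, the groups $P_t$ are $F$-stable. If $d\geq2$, the pair $(P_t,P_{t'})$ is admissible for $t\leq t'\leq t+\pi/d$. In both cases \S\ref{ss:change} provides isomorphisms $j_{P_{t'},P_t}$ for $t\leq t'\leq t+\pi/d$, and they satisfy~\eqref{eq:trans} on every interval of length $\pi/d$. Define $\cF_{k,u}$ to be the space of families
\[
(m_t)\in\prod_{t\in\bR\text{ generic}}\cR(P_t)\quad\text{with}\quad m_{t'}=j_{P_{t'},P_t}(m_t)\ \text{ whenever }t\leq t'\leq t+\pi/d .
\]
Evaluation at any generic $t$ is an isomorphism $\cF_{k,u}\to\cR(P_t(u))$.

If $t$ is generic for $u$, it is generic for all nearby $u'$, and $P_t(u')=P_t(u)$. So evaluation at $t$ trivializes the family $\cF_k$ near $u$. Two such trivializations differ by a product of maps $j$ attached to finitely many generic values, and this product is locally constant in $u$. Hence $\cF_k$ is a local system on $\fz_k^\circ$. For $\gamma=(n,\xi)\in\cS$ we have ${}^nP_t(u)=P_t(nu)$, so the maps $a_\gamma$ act on $\cF_k$.

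Finally, set $\fz=\bigoplus\fz_k$, $\fz^\circ=\prod\fz_k^\circ$ and
\[
\cF_{(u_1,\dots,u_m)}=\cF_{1,u_1}\otimes_{\bK H_1^F}\cF_{2,u_2}\otimes_{\bK H_2^F}\cdots\otimes_{\bK H_{m-1}^F}\cF_{m,u_m}.
\]
By~\eqref{eq:sym} the tensor product of the maps $a_\gamma$ is well defined and has the required properties. Property~(1) is the transitivity of Lusztig induction~\cite[\S 3.3]{GM}.
\end{proof}

Let $\theta$ be a linear character of $\tT^F$, let $V$ be a simple $\bK\tL^F$-module, and set
\[
C=\bigl(\cS(T)_\theta\cap\cS(L)_V\bigr)/T^F .
\]
This group maps to $A_\theta$ and to $A_V$. We denote by $\beta_\theta|_C$ and $\beta_V|_C$ the pullbacks of the two classes.

\begin{proposition}
\label{prop:transfer}
In $\sH^2(C)$ we have $\langle V,R_{\tT}^{\tL}(\theta)\rangle\cdot(\beta_\theta|_C-\beta_V|_C)=0$.
\end{proposition}

\begin{proof}
Consider the local systems $\mathcal E^i=\Hom_{\tL^F}(V,\cF^i\otimes_{\bK\tT^F}\theta)$ on $\fz^\circ$. For $\gamma\in\cS(T)_\theta\cap\cS(L)_V$, choose $\gamma$-operators $I_\gamma$ on $\theta$ and $I'_\gamma$ on $V$. By~\eqref{eq:sym}, the formula
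\[
f\mapsto(a_\gamma\otimes I_\gamma)\circ f\circ(I'_\gamma)^{-1}
\]
defines an isomorphism $\mathcal E^i_u\to\mathcal E^i_{\gamma u}$. It is the identity if $\gamma\in T^F$ and the two operators are given by the action of $\gamma$. Thus $\mathcal E^i$ is $(\beta_\theta|_C-\beta_V|_C)$-equivariant under $C$. Apply Lemma~\ref{lem:hyperplanes} for each $i$ and take the alternating sum.
\end{proof}

\section{Cuspidal representations}
\label{sec:cusp}

In this section $\bk=\bK$, and $\tG$ has connected center unless we say otherwise.

\subsection{Tori}

\begin{proposition}
\label{prop:tori}
Let $T$ be an $F$-stable maximal torus of $G$. Every linear character $\theta$ of $\tT^F$ is extendible.
\end{proposition}

\begin{proof}
Let $\theta_0=\theta|_{T^F}$. We apply Proposition~\ref{prop:transfer} to the trivial embedding $G\subseteq G$, with $L=G$. The groups $A_V$ are then trivial, so $\alpha_{\theta_0}$ is killed by the multiplicity of every simple $\bK G^F$-module in $R_T^G(\theta_0)$.

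Let $\Gamma$ be a Gelfand--Graev character of $G^F$. It induces to the Gelfand--Graev character $\widetilde\Gamma$ of $\tG^F$, and $R_T^G(\theta_0)$ is the restriction of $R_{\tT}^{\tG}(\theta)$. By~\cite[\S 10]{DL},
\[
\langle\Gamma,R_T^G(\theta_0)\rangle=\langle\widetilde\Gamma,R_{\tT}^{\tG}(\theta)\rangle=\pm1 .
\]
Hence $\alpha_{\theta_0}=0$, and $\theta_0$ has an extension $\hat\theta_0$ to its stabilizer. We let $(n,\xi)\in\cS(T)_\theta$ act by the scalar $\hat\theta_0(n)$.
\end{proof}

\subsection{Cuspidal unipotent characters}

Consider a simple group with root system $\Psi$, on which Frobenius acts through a diagram automorphism $\sigma$. For a unipotent character $\mu$ and $y\in W(\Psi)\sigma$, let $f_\mu(y)$ be the multiplicity of $\mu$ in the Deligne--Lusztig character induced from the trivial character of a torus of type $y$. The next lemma collects known facts. We use the classification and the notation of~\cite[\S 13.7--13.9]{Ca}.

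\begin{lemma}
\label{lem:unipotent}
If $\mu$ is cuspidal, there is $y\in W(\Psi)\sigma$ such that $f_\mu(y)=\pm1$ and such that the $W(\Psi)$-conjugacy class of $y$ is stable under the normalizer of $W(\Psi)\sigma$ in $\Aut(\Psi)$.
\end{lemma}

\begin{proof}
In type ${}^2A$, the function $f_\mu$ is up to sign an irreducible character of a symmetric group. It takes the value $\pm1$ on the class given by the diagonal hook lengths, by the Murnaghan--Nakayama rule.

In types $B$, $C$, $D$ and ${}^2D$, the symbol of $\mu$ has rows $\{0,1,\dots,e\}$ and $\varnothing$. It has exactly one $e$-cohook, whose removal gives the symbol of the same shape with $e-2$ in place of $e$. By Asai's formula for Lusztig restriction~\cite[\S 4.6]{GM}, we have $f_\mu(y)=\pm1$ for the signed permutation $y$ with negative cycles of lengths $e,e-2,e-4,\dots$.

In the split exceptional types, an element $y$ with $f_\mu(y)=\pm1$ is given for each cuspidal $\mu$ in~\cite{Lu4}. The characters ${}^3D_4[-1]$, ${}^2E_6[\theta]$ and ${}^2E_6[\theta^2]$ have multiplicity $\pm1$ for the twisted Coxeter class~\cite{Lu1}. The remaining characters ${}^3D_4[1]$ and ${}^2E_6[1]$ have degrees
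\[
\tfrac12q^3\Phi_1^2\Phi_{12}\qquad\text{and}\qquad\tfrac16q^7\Phi_1^4\Phi_8\Phi_{10}\Phi_{12}\Phi_{18}.
\]
Let $y$ be regular for a primitive sixth root of unity $\zeta$. By Springer's theorem on fake degrees~\cite{Spr}, $|f_\mu(y)|$ is the absolute value of the degree polynomial at $\zeta$. This is $1$ in both cases.

The stability condition is automatic if $\Aut(\Psi)$ is $W(\Psi)$ or $W(\Psi)\times\{\pm1\}$. It is also automatic in types ${}^2D$ and ${}^3D_4$, where the normalizer is generated by $W(\Psi)$ and $y$. In split type $D_n$, our element has negative cycles, so its class is stable under $W(B_n)$. For $n=4$ it is the Coxeter class, which is stable under triality as well.
\end{proof}

\subsection{The cuspidal case}

\begin{proposition}
\label{prop:cuspidal}
Let $L$ be a Levi subgroup of $G$. Every cuspidal simple $\bK\tL^F$-module $V$ is extendible.
\end{proposition}

\begin{proof}
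\emph{Step 1: Jordan decomposition.} Fix an $F$-stable maximal torus of $\tL$, with cocharacter lattice $Y$ on which $F$ acts as $q\phi$. Let $\Phi_L$ be the root system of $L$, and let $W_L\subseteq W_G$ be the Weyl groups. By~\cite[\S 5]{DL}, the $\tL^F$-classes of pairs $(\tT,\theta)$ in $\tL$ correspond to the $W_L$-orbits of pairs $(x,s)$, where $x\in W_L\phi$ and $s:Y\to\bK^\times$ is a homomorphism with $s\circ qx=s$.

Let $W\subseteq W_G$ be the group of elements which normalize $\Phi_L$ and the coset $W_L\phi$. Then $W/W_L=\rN_G(L)^F/L^F$. The elements of $\Xi$ define $W_G$-invariant homomorphisms $Y\to\bK^\times$, which are trivial on coroots. The action of $\cS(L)$ on classes of pairs $(\tT,\theta)$ comes from an action of $W\times\Xi$ on pairs $(x,s)$, in which $W$ acts naturally and $\Xi$ translates $s$.

The module $V$ determines the $W_L$-orbit of $s$, and we fix $s$ in this orbit. Since $\tL$ has connected center, the stabilizer $W_s$ of $s$ in $W_L$ is the Weyl group of
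\[
\Phi_s=\{\alpha\in\Phi_L\mid s(\alpha^\vee)=1\}.
\]
The elements $x$ which can be paired with $s$ form a coset $W_s\sigma$, where $\sigma$ preserves a basis of $\Phi_s$. Let $f(x)$ be the multiplicity of $V$ in the Deligne--Lusztig character of type $(x,s)$. Lusztig's Jordan decomposition~\cite[Theorem~4.23]{Lu2} says that $f=\pm f_\mu$, for a unipotent character $\mu$ of a group with Weyl group $W_s$ and Frobenius action $\sigma$. The character $\mu$ is cuspidal because $V$ is, see~\cite[\S 3.2]{GM}.

Let $B\subseteq W\times\Xi$ be the group of elements which fix $s$ and whose image in $\cS(L)/L^F$ lies in $A_V$. The map $B\to A_V$ is onto, with kernel $W_s$. The group $B$ preserves $\Phi_s$, the coset $W_s\sigma$ and the function $f$.

\emph{Step 2: choice of a torus.} Write $\Phi_s=\Psi_1\sqcup\dots\sqcup\Psi_t$, where $\sigma$ permutes the irreducible components of each $\Psi_i$ transitively. Then $W_s\sigma$ identifies with the product of the cosets $W(\Psi_i)\sigma$, and $f=\pm\prod f_i$ accordingly.

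Let $\Psi_i^0$ be one of the $k$ components of $\Psi_i$. The map $x_i\mapsto x_i^k|_{\Psi_i^0}$ is a bijection from conjugacy classes in $W(\Psi_i)\sigma$ to conjugacy classes in $W(\Psi_i^0)\sigma^k$. It identifies $f_i$ with the function attached to a cuspidal unipotent character of a simple group. An automorphism of $\Psi_i$ normalizing $W(\Psi_i)\sigma$ can be multiplied by a power of $x_i$ so as to stabilize $\Psi_i^0$. Hence Lemma~\ref{lem:unipotent} gives $x_i$ with $f_i(x_i)=\pm1$, whose class is stable under all such automorphisms.

The group $B$ permutes the $f_i$ up to scalars. These scalars are signs, since each $f_i$ is integer-valued and takes a value $\pm1$. Choose $x_i$ for one index in each $B$-orbit and transport it to the other indices. We obtain $x\in W_s\sigma$ with $f(x)=\pm1$, whose $W_s$-class is $B$-stable.

Let $(\tT,\theta)$ be of type $(x,s)$. The group $C$ of Proposition~\ref{prop:transfer} is the centralizer of $x$ in $B$. It therefore maps onto $A_V$, with kernel
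\[
N=N_1\times\dots\times N_t,\qquad N_i=\{w\in W(\Psi_i)\mid wx_i=x_iw\}.
\]
By Propositions~\ref{prop:transfer} and~\ref{prop:tori}, the inflation of $\beta_V$ to $C$ is zero.

\emph{Step 3: inflation is injective.} By \S\ref{ss:obstruction}, it remains to extend each $C$-invariant linear character $\kappa=\prod\kappa_i$ of $N$ to $C$. Let $C_i\subseteq\Aut(\Psi_i)$ be generated by $x_i$ and by the image of the stabilizer of $i$ in $C$. By Lemma~\ref{lem:tensor}(1), it suffices to extend $\kappa_i$ to $C_i$.

The element $x_i$ is central in $C_i$. So $\kappa_i$ extends to $N_i\langle x_i\rangle$, and any extension is $C_i$-invariant. The group $C_i$ is generated by $x_i$ and the stabilizer of $\Psi_i^0$. An element of this stabilizer which acts on $\Psi_i^0$ through $W(\Psi_i^0)$ belongs to $N_i$, because it commutes with $x_i$. Hence $C_i/N_i\langle x_i\rangle$ is a subquotient of $\Aut(\Psi_i^0)/W(\Psi_i^0)$, and so of $\fS_3$. Its second cohomology vanishes, and $\kappa_i$ extends to $C_i$.
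\end{proof}

\section{Harish-Chandra series}
\label{sec:series}

\subsection{Intertwining operators}

We need the Howlett--Lehrer construction~\cite{HL1,GHM} in a form which keeps track of symmetries. In this subsection $\mathrm{char}(\bk)\neq p$, and the embedding $G\subseteq\tG$ is arbitrary. Let $L$ be a Levi subgroup of $G$, let $M$ be a split Levi subgroup of $L$, and let $X$ be a cuspidal simple $\bk\tM^F$-module. \emph{We assume that $X$ is extendible}, and fix a corresponding action $\gamma\mapsto I_\gamma$.

Let $\mathfrak a$ be the real span of the cocharacters of the maximal split torus in the center of $\tM$. The roots of $L$ outside $M$ define hyperplanes in $\mathfrak a$, which we call \emph{walls}. Their chambers correspond to the $F$-stable parabolic subgroups of $\tL$ with Levi factor $\tM$. The group
\[
B=\bigl(\cS(M)_X\cap\cS(L)\bigr)/M^F
\]
acts on $\mathfrak a$, and its normal subgroup $W_X=\rN_L(M)^F_X/M^F$ acts faithfully. Let $W_X^{\mathrm r}$ be generated by the reflections in $W_X$. Their fixed hyperplanes are walls, which we call \emph{mirrors}. Fix a chamber $\cC$ of $W_X^{\mathrm r}$ and a parabolic subgroup $P$ whose chamber lies in $\cC$. For $b\in B$, let $l(b)$ be the number of mirrors separating $\cC$ from $b\cC$. Finally, set $X_Q=\cR(Q)\otimes_{\bk\tM^F}X$ for each parabolic subgroup $Q$ as above.

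\begin{proposition}
\label{prop:HL}
There are $\gamma$-operators $\tau_\gamma$ on $X_P$, for $\gamma\in\cS(M)_X\cap\cS(L)$, with the following properties.
\begin{enumerate}
\item For $m\in M^F$, the operator $\tau_m$ is the action of $m$. We have $\tau_\gamma\tau_{\gamma'}=\tau_{\gamma\gamma'}$ if the images $b,b'\in B$ satisfy $l(bb')=l(b)+l(b')$.
\item For $w\in W_X$ with representative $n$, the operator $t_w=n^{-1}\tau_n$ depends only on $w$. The $t_w$ form a basis of $\End_{\tL^F}(X_P)$. We have $t_wt_{w'}=t_{ww'}$ if $l(ww')=l(w)+l(w')$, and $t_s^2\in\bk^\times+\bk t_s$ for each simple reflection $s$ of $W_X^{\mathrm r}$.
\item If the image $b$ of $\gamma$ stabilizes $\cC$, then $\tau_\gamma t_w\tau_\gamma^{-1}=t_{bwb^{-1}}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q,Q'$ be adjacent along a wall $Z$, and let $\tM_Z$ be the centralizer of $Z$ in $\tL$. The map $j_{Q',Q}:X_Q\to X_{Q'}$ is obtained by Harish-Chandra induction from the analogous map for $\tM_Z$. By the Mackey formula and cuspidality, the module induced from $X$ to $\tM_Z^F$ has an endomorphism algebra of dimension $2$ if $Z$ is a mirror, and of dimension $1$ otherwise. In the second case $j_{Q,Q'}j_{Q',Q}$ is thus a nonzero scalar $c_Z$. It depends only on the $B$-orbit of $Z$. Choose square roots of the $c_Z$ which are constant on $B$-orbits.

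For arbitrary $Q,Q'$, let $j'_{Q',Q}$ be $j_{Q',Q}$ divided by the product of the $c_Z^{1/2}$, over the walls $Z$ which separate $Q$ from $Q'$ and are not mirrors. We claim that
\begin{equation}
\label{eq:normalized}
j'_{Q'',Q'}\,j'_{Q',Q}=j'_{Q'',Q}
\end{equation}
if no mirror separates $Q'$ from both $Q$ and $Q''$. By induction along a minimal gallery, we may assume that $Q'$ and $Q''$ are adjacent along a wall $Z$. If $Z$ does not separate $Q$ from $Q'$, the claim is~\eqref{eq:trans}. Otherwise $Z$ is not a mirror, and~\eqref{eq:trans} gives $j'_{Q',Q}=j'_{Q',Q''}j'_{Q'',Q}$. The claim follows since $j'_{Q'',Q'}j'_{Q',Q''}=1$.

Now set $\tau_\gamma=j'_{P,bP}\circ(a_\gamma\otimes I_\gamma)$, where $b$ is the image of $\gamma$. The maps $j'$ commute with the $a_\gamma\otimes I_\gamma$, so~(1) follows from~\eqref{eq:sym} and~\eqref{eq:normalized}. In turn, (1) implies~(3), the independence of $t_w$ of $n$, and the product formula in~(2). Up to nonzero scalars the $t_w$ are the usual intertwining operators, which form a basis by~\cite{HL1,GHM}.

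Finally, let $s$ be a simple reflection with mirror $Z$, and choose $Q$ whose chamber lies in $\cC$ and has a face in $Z$. By~\eqref{eq:normalized}, $j'_{Q,P}$ conjugates $t_s$ to the analogous operator for $Q$. The latter is invertible, and is induced from the $2$-dimensional algebra attached to $\tM_Z$. This gives the quadratic relation.
\end{proof}

\subsection{Extension}

\begin{theorem}
\label{thm:tilde}
Assume that $\tG$ has connected center, and let $L$ be a Levi subgroup of $G$. Every simple $\bK\tL^F$-module $V$ is extendible.
\end{theorem}

\begin{proof}
Let $(\tM,X)$ be a cuspidal pair in $\tL$ whose Harish-Chandra series contains $V$. Since $M$ is a Levi subgroup of $G$, the module $X$ is extendible by Proposition~\ref{prop:cuspidal}. So Proposition~\ref{prop:HL} applies. Since $\tL$ has connected center, $W_X$ is generated by reflections~\cite[Theorem~8.6]{Lu2}; that is, $W_X=W_X^{\mathrm r}$.

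The pair $(\tM,X)$ is determined by $V$ up to conjugacy under $\tL^F=L^F\tM^F$. Hence the stabilizer of $V$ in $B$ maps onto $A_V$, with kernel $W_X$. Its subgroup $A$ stabilizing $\cC$ therefore maps isomorphically onto $A_V$.

Set $\cH=\End_{\tL^F}(X_P)$ and $E=\Hom_{\tL^F}(V,X_P)$, a simple $\cH$-module. By Proposition~\ref{prop:HL}(2), $\cH=\cH_1\otimes\dots\otimes\cH_t$, with one factor for each irreducible component of $W_X$. By Proposition~\ref{prop:HL}(3), the group $A$ acts on $\cH$ by permuting the generators $t_s$. The operators $\tau_\gamma$ are multiplicative on the preimage of $A$. So, if $I'_\gamma$ are $\gamma$-operators on $V$, the formula
\[
f\mapsto\tau_\gamma\circ f\circ(I'_\gamma)^{-1}
\]
defines a projective action of $A$ on $E$, with class $-\beta_V$, which is compatible with the action on $\cH$.

Write $E=E_1\otimes\dots\otimes E_t$. The stabilizer of $i$ in $A$ preserves the isomorphism class of $E_i$. It acts on $\cH_i$ through automorphisms of a connected Coxeter graph of finite type, and thus through a subgroup of $\fS_3$. It therefore acts linearly and compatibly on $E_i$. By Lemma~\ref{lem:tensor}(2), $A$ has a compatible linear action on $E$. By Schur's lemma the two actions on $E$ differ by scalars, so $\beta_V=0$.
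\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\tG$ with connected center. Every simple $\bK L^F$-module is a summand of the restriction of a simple $\bK\tL^F$-module. So Theorem~\ref{thm:tilde} and Lemma~\ref{lem:descent} prove the statement over $\bK$, and hence in characteristic $0$. The general case follows from Proposition~\ref{prop:modular}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We apply Proposition~\ref{prop:HL} with $\tG=G$ and with the pair $L\subseteq G$ in place of $M\subseteq L$. Its hypothesis holds by Theorem~\ref{thm:main}. By part~(2), the $t_s$ satisfy the braid relations and quadratic relations with nonzero constant term. The elements $t_\omega$, for $\omega\in\Omega$, multiply as in $\Omega$ and permute the $t_s$ by conjugation.

Simple reflections which are conjugate in $W_X$ give conjugate operators. We can therefore rescale the $t_s$, by factors which are constant on conjugacy classes, so that $(t_s+1)(t_s-q_s)=0$ with $q_s\in\bk^\times$. This gives a surjection from $\cH\rtimes\Omega$ onto the endomorphism algebra. Both algebras have dimension $|W_X|$.
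\end{proof}

\begin{remark}
The proof of Lemma~\ref{lem:descent} gives two more facts about an irreducible character $\chi$ of $L^F$. First, an element of $\rN_G(L)^F$ which stabilizes the $\tL^F$-orbit of $\chi$ stabilizes $\chi$. Second, restriction from $\tL^F$ to $L^F$ is multiplicity free. The latter is a theorem of Lusztig~\cite{Lu3}.
\end{remark}

\subsection{Two examples}

As in the generalized Springer correspondence (see~\cite[\S 5.3]{PR}, which reproduces an example from~\cite{AMS}), the cocycle can be nontrivial if the ambient group is disconnected.

\begin{example}
Let $q$ be odd, let $T$ be the diagonal torus of $G=\mathrm{SL}_2$, and let $\theta$ be the character of order $2$ of $T^F$. Let $a\in\mathbb{F}_q^\times$ be a nonsquare, and let $G^+\subseteq\mathrm{GL}_2$ be generated by $G$ and $g=\mathrm{diag}(a,1)$. The character $\theta$ is stable under $\rN_{G^+}(T)^F$. If $n\in\rN_G(T)^F\smallsetminus T^F$, the commutator of $g$ and $n$ is $\mathrm{diag}(a,a^{-1})$, on which $\theta$ takes the value $-1$. So $\theta$ does not extend. The argument for Proposition~\ref{prop:tori} breaks down because $g$ exchanges the two constituents of $R_T^G(\theta)$.
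\end{example}

The second example shows why we had to pass through cuspidal modules, rather than apply Proposition~\ref{prop:transfer} to an arbitrary $V$.

\begin{example}
In type $B_4$, consider the unipotent character $\mu$ labelled by the bipartition $((1,1),(2))$. It is alone in its family, so $f_\mu$ is the corresponding character of $W(B_4)$. This character is induced from a linear character of $W(B_2)\times W(B_2)$. Modulo $2$, its value at $w$ is therefore the number of $2$-element subsets of $\{1,2,3,4\}$ which are stable under $w$. These subsets come in complementary pairs. Hence $\mu$ has even multiplicity in every Deligne--Lusztig character, and Proposition~\ref{prop:transfer} gives no information on classes of order $2$.
\end{example}

\begin{thebibliography}{AHJR}

\bibitem[AHJR]{AHJR} P.~Achar, A.~Henderson, D.~Juteau, S.~Riche, \emph{Modular generalized Springer correspondence II: classical groups}, J. Eur. Math. Soc. 19 (2017), 1013--1070.

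\bibitem[AMS]{AMS} A.-M.~Aubert, A.~Moussaoui, M.~Solleveld, \emph{Generalizations of the Springer correspondence and cuspidal Langlands parameters}, Manuscripta Math. 157 (2018), 121--192.

\bibitem[BM]{BM} M.~Brou\'e, J.~Michel, \emph{Sur certains \'el\'ements r\'eguliers des groupes de Weyl et les vari\'et\'es de Deligne--Lusztig associ\'ees}, in Finite reductive groups (Luminy, 1994), Birkh\"auser, 1997, 73--139.

\bibitem[Br]{Br} J.~Brough, \emph{Characters of normalisers of $d$-split Levi subgroups in $\mathrm{Sp}_{2n}(q)$}, preprint (2022).

\bibitem[BS]{BS} J.~Brough, B.~Sp\"ath, \emph{On the Alperin--McKay conjecture for simple groups of type $A$}, J. Algebra 558 (2020).

\bibitem[CS]{CS} M.~Cabanes, B.~Sp\"ath, \emph{The McKay conjecture on character degrees}, arXiv:2410.20392.

\bibitem[Ca]{Ca} R.~Carter, \emph{Finite groups of Lie type: conjugacy classes and complex characters}, Wiley, 1985.

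\bibitem[CR]{CR} C.~Curtis, I.~Reiner, \emph{Methods of representation theory}, Vol.~I, Wiley, 1981.

\bibitem[DL]{DL} P.~Deligne, G.~Lusztig, \emph{Representations of reductive groups over finite fields}, Ann. of Math. 103 (1976), 103--161.

\bibitem[DM]{DM} F.~Digne, J.~Michel, \emph{Parabolic Deligne--Lusztig varieties}, Adv. Math. 257 (2014), 136--218.

\bibitem[DD]{DD} R.~Dipper, J.~Du, \emph{Harish-Chandra vertices}, J. Reine Angew. Math. 437 (1993), 101--130.

\bibitem[Ge]{Ge} M.~Geck, \emph{A note on Harish-Chandra induction}, Manuscripta Math. 80 (1993), 393--401.

\bibitem[GHM]{GHM} M.~Geck, G.~Hiss, G.~Malle, \emph{Towards a classification of the irreducible representations in non-describing characteristic of a finite group of Lie type}, Math. Z. 221 (1996), 353--386.

\bibitem[GM]{GM} M.~Geck, G.~Malle, \emph{The character theory of finite groups of Lie type: a guided tour}, Cambridge University Press, 2020.

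\bibitem[HN]{HN} X.~He, S.~Nie, \emph{Minimal length elements of finite Coxeter groups}, Duke Math. J. 161 (2012), 2945--2967.

\bibitem[HL1]{HL1} R.~Howlett, G.~Lehrer, \emph{Induced cuspidal representations and generalised Hecke rings}, Invent. Math. 58 (1980), 37--64.

\bibitem[HL2]{HL2} R.~Howlett, G.~Lehrer, \emph{On Harish-Chandra induction and restriction for modules of Levi subgroups}, J. Algebra 165 (1994), 172--183.

\bibitem[Ka]{Ka} T.~Kaletha, \emph{Supercuspidal $L$-packets}, arXiv:1912.03274.

\bibitem[Lu1]{Lu1} G.~Lusztig, \emph{Coxeter orbits and eigenspaces of Frobenius}, Invent. Math. 38 (1976), 101--159.

\bibitem[Lu2]{Lu2} G.~Lusztig, \emph{Characters of reductive groups over a finite field}, Ann. of Math. Studies 107, Princeton University Press, 1984.

\bibitem[Lu3]{Lu3} G.~Lusztig, \emph{On the representations of reductive groups with disconnected centre}, Ast\'erisque 168 (1988), 157--166.

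\bibitem[Lu4]{Lu4} G.~Lusztig, \emph{Rationality properties of unipotent representations}, J. Algebra 258 (2002), 1--22.

\bibitem[PR]{PR} K.~I.~Psaromiligkos, S.~Riche, \emph{On the modular generalized Springer correspondence for disconnected groups}, arXiv preprint (March 2025).

\bibitem[Ro]{Ro} D.~Rossi, \emph{Inductive local-global conditions and generalized Harish-Chandra theory}, J. Pure Appl. Algebra 228 (2024).

\bibitem[Sp1]{Sp1} B.~Sp\"ath, \emph{The McKay conjecture for exceptional groups and odd primes}, Math. Z. 261 (2009), 571--595.

\bibitem[Sp2]{Sp2} B.~Sp\"ath, \emph{Sylow $d$-tori of classical groups and the McKay conjecture, I and II}, J. Algebra 323 (2010), 2469--2509.

\bibitem[Spr]{Spr} T.~A.~Springer, \emph{Regular elements of finite reflection groups}, Invent. Math. 25 (1974), 159--198.

\end{thebibliography}

\end{document}
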